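\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs,hyperref}

\newcommand{\LL}{\mathbb L}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\bA}{\mathbb A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathscr K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ee}{\mathbf e}
\newcommand{\RF}{\mathrm{RF}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Lag}{Lag}

\newtheorem{mainthm}{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}

\begin{document}

\title[The fundamental lemma before realization]{The fundamental lemma before realization: unitary groups, weights, and pseudo-finite fields}
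\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Jacquet--Rallis fundamental lemma, and the Langlands--Shelstad and weighted fundamental lemmas for unitary Lie algebras, as identities in the localized Grothendieck ring of pseudo-finite fields. No passage to motives and no completion is needed. We add one relation: an $n$-to-$1$ definable map multiplies classes by $n$. We also show that the Jacquet--Rallis identity fails in the localized Grothendieck ring of varieties, whatever classes replace its signs.
\end{abstract}

\maketitle

\section{Introduction}

Orbital integrals are among the main examples of motivic integrals in the sense of Cluckers and Loeser \cite{CLo,CLexp}. This is why the fundamental lemma, proved in positive characteristic by Laumon and Ng\^o for unitary groups \cite{LN} and by Ng\^o in general \cite{Ngo}, can be moved between local fields \cite{CHL}. It also raises a finer question, in the spirit of Hales \cite{Ha}: are the two sides already equal as motivic integrals? Cluckers and Halupczok \cite{CH} name this question, with a reference to \cite{LW}, as a motivation for their non-nullity theorem. Forey, Loeser and Wyss \cite{FLW}, following the strategy of \cite{GWZ}, proved a motivic fundamental lemma after applying the Denef--Loeser map from definable sets over pseudo-finite fields to virtual motives.

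In this paper we work before that map is applied. We prove the Jacquet--Rallis fundamental lemma (Theorem \ref{thm:JR}) and Arthur's weighted fundamental lemma for unitary Lie algebras (Theorem \ref{thm:WFL}), which contains the theorem of Laumon and Ng\^o. Thus these identities follow from cutting and pasting, definable bijections, and counting the fibers of finite maps. Cutting and pasting varieties is not enough (Theorem \ref{thm:fail}).

\bigskip

The numerical identities are known. The Jacquet--Rallis lemma is due to Yun \cite{Yun}. Beuzart-Plessis \cite{BP} gave a local proof based on work of Zhang \cite{Zh}, and Xiao \cite{Xi} showed that the lemma implies the unweighted endoscopic one. The weighted lemma was proved for split groups by Chaudouard and Laumon \cite{ChL}, and recently for non-split groups by Halleck-Dub\'e \cite{HD}; see also \cite{WFL}. We know of no earlier motivic form of the Jacquet--Rallis lemma or of the weighted lemma.

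\subsection{}
Let $k_0$ be a field of characteristic zero and let $\delta\in k_0^\times$. Let $\cS$ be an elementary class of pseudo-finite fields $k\supset k_0$ in which $\delta$ is not a square, and put $k'=k(\sqrt\delta)$.

\begin{mainthm}[Jacquet--Rallis]\label{thm:JR}
Let $P,Q\in k_0[[t]][T]$ be coprime over $k_0((t))$, with $P$ monic, and put $B=k_0[[t]][T]/(P,Q)$. Then, in $\cK$,
\[
\sum_{i\ge0}(-1)^i[\Hilb^i(B)]=[\Lag(B)].
\]
\end{mainthm}

The notation is as follows.
\begin{itemize}
\item $\cK$ is the Cluckers--Loeser ring of motivic constants for residue fields in $\cS$, tensored with $\QQ$, modulo the relation that $[Y]=n[Y']$ if there is an $n$-to-$1$ definable map $Y\to Y'$. See Definition \ref{def:K}.
\item $\Hilb^i(B)$ is the definable set of ideals of codimension $i$ in $B\otimes k$.
\item $\Lag(B)$ is the definable set of ideals of $B\otimes k'$ whose annihilator is their conjugate.
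\end{itemize}
Section \ref{sec:JR} identifies the two sides with the orbital integrals of \cite{Yun}.

For the second theorem, let $P$ be separable. Each irreducible factor of $P$ is either inert or split in $k'((t))$. Let $a,b$ be disjoint nonempty sets of inert factors, and let $I$ be the set of split factors. These data give an elliptic element of a Levi subalgebra of a unitary Lie algebra, and an endoscopic datum for that Levi. In Section \ref{sec:weighted} we define the weighted $\kappa$-orbital integral $J_I(a,b)$ and Arthur's stable terms $s_S(a)$. We write $r(\cdot,\cdot)$ for the order of a resultant and $\LL$ for the class of the affine line.

\begin{mainthm}[Weighted fundamental lemma]\label{thm:WFL}
Suppose that $\cS$ is complete in the sense of Section \ref{sec:ring}. Then, in $\cK$,
\[
J_I(a,b)=\sum_{S\sqcup S'=I}(-\LL)^{r(a\cup S,\,b\cup S')}\,s_S(a)\,s_{S'}(b).
\]
For $I=\emptyset$ this is the Langlands--Shelstad fundamental lemma for unitary Lie algebras.
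\end{mainthm}

Completeness only serves to make the factorization of $P$ the same throughout $\cS$.

\subsection{}
One may ask for Theorem \ref{thm:JR} with $\Hilb^i(B)$ and $\Lag(B)$ viewed as $k_0$-varieties. The natural substitute for the sign $-1$ is then $[\operatorname{Spec}k_0(\sqrt\delta)]-1$. This works for Chow motives (Corollary \ref{cor:Chow}), but for varieties no substitute works. Put $\bA=\QQ[\LL,\LL^{-1},(1-\LL^{-i})^{-1}:i\geq1]$.

\begin{mainthm}\label{thm:fail}
Suppose that $k_0$ has infinitely many quadratic extensions, as do $\QQ$ and $\mathbb C(x)$. Then there are no $\epsilon_0,\epsilon_1,\epsilon_2$ in $K_0(\mathrm{Var}_{k_0})\otimes_{\ZZ[\LL]}\bA$ such that $\sum_i\epsilon_i[\Hilb^i(B)]=[\Lag(B)]$ for all $B$ of dimension $2$ as in Theorem \ref{thm:JR}.
\end{mainthm}

Our method is specific to unitary groups. For other groups we do not know whether the identities of \cite{FLW} hold in $\cK$.

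\subsection{Description of the ideas}
The proof of Theorem \ref{thm:JR} follows the induction of Beuzart-Plessis: exchanging $P$ and $Q$ settles one case, and an uncertainty principle for $\mathrm{SL}_2$ gives the rest. Two analytic ingredients have to be replaced. Instead of Zhang's theorem on Fourier transforms, we write both sides as finite Fourier transforms of two functions of a lattice, which visibly have the same homogeneity (Proposition \ref{prop:fourier}). Instead of discarding sets of measure zero, we take finite differences, which reduce everything to finite-dimensional vector spaces over $k$. A version of the evaluation theorem of \cite{CH} lets us argue one parameter value at a time.

For Theorem \ref{thm:WFL} we let $Q$ tend to zero, as Xiao does. Both sides become quasi-polynomials in the valuations of $Q$, and we take their constant terms. On the linear side, the generating series of these terms is a product. On the unitary side, it is the generating series of the weighted orbital integrals, times a unit that does not depend on $a$ and $b$. This last step (Proposition \ref{prop:local}) is modeled on the local Euler--Maclaurin formula \cite{BV}. It is related in spirit to the formula for reducible curves in \cite{MSV}.

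\section{Counting in pseudo-finite fields}\label{sec:ring}

Definable means $\cS$-definable as in \cite[Section 2]{CH}, in the ring language with constants for $k_0$. We write $\RF$ for the affine line. We call $\cS$ \emph{complete} if its members are elementarily equivalent and $k_0$ is relatively algebraically closed in them.

\begin{defn}\label{def:K}
Let $X$ be definable. Take the group generated by symbols $[Y,g]$, for definable maps $Y\to X$ and $g:Y\to\RF$, with the following relations:
\begin{enumerate}
\item invariance under definable bijections over $X$, and additivity in $Y$;
\item $[Y\times\RF,\,g+\mathrm{pr}_{\RF}]=0$;
\item $[Y,g\circ p]=n[Y',g]$ if $p:Y\to Y'$ is a definable map over $X$ all of whose fibers have $n\geq1$ elements.
\end{enumerate}
Fiber products make this group a ring. Let $\cK^{\rm e}(X)$ be its tensor product with $\bA$ over $\ZZ[\LL]$. Define $\cK(X)$ in the same way, omitting $g$ and (2). Write $\cK$ if $X$ is a point.
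\end{defn}

Pull-back and push-forward along definable maps respect the relations, and satisfy the Fubini and projection formulas. We write push-forwards as sums, and put $\ee(g)=[X,g]$. The linear map $[Y,g]\mapsto[g^{-1}(0)]-[g^{-1}(1)]$ retracts $\cK^{\rm e}(X)$ onto $\cK(X)$, so $\cK(X)$ is a subring of $\cK^{\rm e}(X)$.

Let $x\in X_k$ be a point, with $k\in\cS$. Let $k_x$ be the relative algebraic closure of $k_0(x)$ in $k$, and let $\cS(x)$ be the complete class of fields elementarily equivalent to $k$ over $k_x$. Taking fibers at $x$ defines the value $f(x)$ of $f\in\cK^{\rm e}(X)$, in the ring attached to $\cS(x)$.

\begin{prop}\label{prop:eval}
If $f(x)=0$ for all points $x$ of $X$, then $f=0$.
\end{prop}
\begin{proof}
We adapt Case 1 of the proof of \cite[Theorem 1]{CH}. After multiplication by a unit of $\bA$, the equality $f(x)=0$ is a sum of finitely many of the relations (1)--(3). They involve a finite tuple $\alpha$ from $k_x$, and their validity is expressed by a formula $\theta(x,\alpha)$. As $\alpha$ is algebraic over $k_0(x)$, we may arrange that $\theta$ defines a set $\widetilde X$ which is $n$-to-$1$ over its image $X'\subset X$. The pull-back of $f$ to $\widetilde X$ is zero. Pushing forward and using (3) gives $nf|_{X'}=0$. By compactness, finitely many such sets $X'$ cover $X$.
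\end{proof}

So an identity which holds over every complete class also holds in definable families. We use this freely.

\begin{prop}\label{prop:sums}
Let $\cS$ be complete, and let the data below be defined over $k_0$.
\begin{itemize}
\item[(a)] For a linear form $g$ on $k^N$, the sum $\sum_y\ee(g(y))$ is $\LL^N$ if $g=0$, and $0$ otherwise. Hence Fourier inversion holds on $k^N$.
\item[(b)] If $l/k$ is a field extension of degree $f$ and $c\in l^\times$, then the set $\{w\in l\otimes_k k':w\bar w=c\}$ has class $\LL^f-(-1)^f$.
\item[(c)] If $h$ is a Hermitian form of rank $\ell$ on $k'^N$, then $\sum_w\ee(h(w,w))=\LL^{2N}(-\LL)^{-\ell}$.
\end{itemize}
\end{prop}
\begin{proof}
Part (a) is relation (2). For (b), let $\chi$ be the quadratic character of the pseudo-finite field $l$, with $\chi(0)=0$. By (3), the set of square roots of $u$ has class $1+\chi(u)$. Summing over $u$ gives $\sum_u\chi(u)=0$. So the class in (b) is
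\[
\sum_{u+v=c}(1+\chi(u))(1+\chi(-\delta v))=\LL^f+\chi(-\delta)\sum_{u\ne0}\chi(c/u-1)=\LL^f-\chi(\delta).
\]
Since $k$ has one extension of each degree, $\chi(\delta)=(-1)^f$. For (c), diagonalize $h$. By (a) and (b), each nonzero diagonal entry contributes $1-(\LL+1)=-\LL$.
\end{proof}

\section{Definition of the orbital integrals and a corollary}

\subsection{Lattices}\label{sec:lattices}
In Sections \ref{sec:lattices}--\ref{sec:weighted} and \ref{sec:aux}, the class $\cS$ is complete and $k\in\cS$. Put $O=k[[t]]$, $K=k((t))$, $O_E=k'[[t]]$ and $E=k'((t))$. We call an object \emph{rational} if it is defined over $k_0((t))$. This field is relatively algebraically closed in $K$.

Let $P\in k_0[[t]][T]$ be monic and separable, with monic irreducible factors $P_j$. Let $R_j=K[T]/(P_j)$ have valuation ring $O_j$, residue degree $f_j$ and rational uniformizer $\pi_j$. Call $j$ \emph{split} if $f_j$ is even, that is, if $E$ embeds in $R_j$, and \emph{inert} otherwise. Let $I$ be the set of split indices. For disjoint sets of indices $W,W'$, put
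\begin{gather*}
P_W=\prod_{j\in W}P_j,\qquad R_W=\prod_{j\in W}R_j,\qquad A_W=O[T]/(P_W),\qquad \tilde A_W=\prod_{j\in W}O_j,\\
\nu_W=\ord N_{R_W/K},\qquad d_W=\ord\operatorname{disc}P_W,\qquad r(W,W')=\ord\operatorname{Res}(P_W,P_{W'}).
\end{gather*}
Note that $r(W,W')$ is even if $W\subset I$. We often drop the subscript $W$. Let $\fc$ be the conductor of $A$ in $\tilde A$, and write $\pi^m=(\pi_j^{m_j})_j$ for $m\in\ZZ^W$.

Let $\cX_W$ be the set of $A$-stable $O$-lattices in $R$. Let $\deg\Lambda$ be the $k$-dimension of $\Lambda$ relative to $A$, so that $\deg\Lambda=\dim\Lambda/A$ if $\Lambda\supset A$. Let $\Lambda^\vee$ be the dual for the trace form. Then $A^\vee=P_W'(T)^{-1}A$ and $\deg\Lambda^\vee=d_W-\deg\Lambda$.

Put $V_W=R_W\otimes_KE$ and $A_E=A\otimes_OO_E$. For rational $\xi\in R^\times$, let $\cY_W(\xi)$ be the set of $A_E$-lattices in $V_W$ that are self-dual for $h_\xi(v,w)=\Tr_{V/E}(\xi v\bar w)$. For $i\in I$ we have $V_{\{i\}}=V_{+i}\oplus V_{-i}$, two copies of $R_i$ exchanged by conjugation. Let $\Xi_W$ be the set of $\pi^m$ with $m_j\in\{0,1\}$ for $j$ inert and $m_j=0$ for $j$ split.

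Lattices lying between two fixed rational lattices form a definable set, and we call such families \emph{bounded}. The group $\Gamma=\{\pi^m\}$ acts freely on $\cX_W$. The lattices with $\tilde A\Lambda=\tilde A$ form a fundamental domain, which is bounded since they satisfy $\fc\subset\Lambda\subset\tilde A$. Likewise the group $\Gamma'$ generated by the elements $(\pi_i,\pi_i^{-1})$, for $i\in W\cap I$, acts freely on $\cY_W(\xi)$ with a bounded fundamental domain. Indeed, if $\tilde A_E\Lambda=g\tilde A_E$, then $g\fc_E\subset\Lambda\subset g\tilde A_E$, and self-duality bounds the valuations of $g\bar g$. A sum over $\cX_W/\Gamma$ or $\cY_W(\xi)/\Gamma'$ means a sum over a bounded definable fundamental domain. For invariant summands the choice does not matter.

\subsection{Jacquet--Rallis integrals}\label{sec:JR}
For rational $\xi\in R^\times\cap A^\vee$, put
\[
\cM_W(\xi;z)=\sum_{\Lambda\in\cX_W,\ 1\in\Lambda,\ \xi\in\Lambda^\vee}z^{\deg\Lambda}\in\cK[z],\qquad
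\cN_W(\xi)=[\{\Lambda\in\cY_W(\xi):1\in\Lambda\}].
\]
The orbital integrals of \cite{Yun} are $\cM_W(\xi;-1)$ and $\cN_W(\xi)$.

Put $Q=P'_W\xi\in A$ and $B=A/QA$. The lattices counted by $\cM$ are those with $A\subset\Lambda\subset Q^{-1}A$. Sending $\Lambda$ to the annihilator of $Q\Lambda/QA$ identifies those of degree $i$ with $\Hilb^i(B)$. The $h_\xi$-dual of an $A_E$-lattice $\Lambda$ is $Q^{-1}(A_E:\bar\Lambda)$, so $\Lambda\mapsto Q\Lambda/QA_E$ identifies the lattices counted by $\cN$ with $\Lag(B)$. Hence Theorem \ref{thm:JR} for $(P_W,Q)$ says that
\begin{equation}\label{eq:JR}
\cM_W(\xi;-1)=\cN_W(\xi).
\end{equation}

\subsection{Weights}\label{sec:weights}
A \emph{signed subset} $\tau$ of $S\subset I$ consists of a set $\underline\tau\subset S$ and a sign for each of its elements. It is \emph{full} if $\underline\tau=S$. Put $V_\tau=\bigoplus_{\alpha\in\tau}V_\alpha$. Take $O_i\subset V_{+i}$ and $O_i^\vee\subset V_{-i}$ as reference lattices. For a lattice $M\subset V_\tau$, let $\rho(M)$ be its $k$-dimension relative to the sum of the reference lattices. Take variables $\lambda_i$, put $\lambda_{\pm i}=\pm\lambda_i$, and define
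\[
C(M)=\sum_{(\alpha_1,\dots,\alpha_p)}\ \prod_{l=1}^p\frac{\exp\big((\lambda_{\alpha_l}-\lambda_{\alpha_{l+1}})\,\rho(M\cap V_{\{\alpha_1,\dots,\alpha_l\}})\big)}{\lambda_{\alpha_l}-\lambda_{\alpha_{l+1}}}.
\]
The sum is over the orderings of $\tau$, and $\lambda_{\alpha_{p+1}}=0$. The poles along $\lambda_\alpha=\lambda_\beta$ cancel between orderings that differ by an adjacent transposition. A pole along $\lambda_\alpha=0$ occurs only when $\alpha$ comes last. Therefore
\begin{equation}\label{eq:res}
C(M)\prod_{\alpha\in\tau}\lambda_\alpha\in\QQ[[\lambda]],\qquad \big(\lambda_\alpha C(M)\big)\big|_{\lambda_\alpha=0}=C(M\cap V_{\tau\setminus\alpha}).
\end{equation}
For $\Lambda\in\cY_W(\xi)$, with $\xi\in\Xi_W$ and $S=W\cap I$, put
\[
\omega(\Lambda)=(-1)^{|S|}\sum_{\sigma\text{ full}}C(\Lambda\cap V_\sigma)\Big|_{\lambda=0}\in\QQ .
\]
The sum is regular, since by \eqref{eq:res} the poles from $+i$ and $-i$ cancel. This is Arthur's formula \cite[Section 6]{Ar81} for his weight, the volume of the convex hull of the Harish-Chandra vectors of $\Lambda$. It is $\Gamma'$-invariant.

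\subsection{Weighted orbital integrals}\label{sec:weighted}
Let $a,b$ be disjoint, possibly empty, sets of inert indices. The sign $\kappa_b(\xi)=(-1)^{\nu_b(\xi)+d_b}$ equals $1$ exactly when $(V_b,h_\xi)$ has a self-dual $O_E$-lattice. For $S\subset I$ and $W=a\cup b\cup S$, put
\[
J_S(a,b)=\sum_{\xi\in\Xi_W}\kappa_b(\xi)\sum_{\Lambda\in\cY_W(\xi)/\Gamma'}\omega(\Lambda).
\]
Thus $J_\emptyset(a,b)$ and $J_\emptyset(a,\emptyset)$ are the $\kappa$-orbital and stable orbital integrals of \cite{LN}.

Let $\cH$ be the commutative $\cK$-algebra with basis $(x^W)_W$, where $x^Wx^{W'}$ is $(-\LL)^{r(W,W')}x^{W\cup W'}$ if $W\cap W'=\emptyset$, and $0$ otherwise. This product keeps track of the discriminant factors and of the sign in the transfer factor. Put
\[
J(a,b)=\sum_{S\subset I}J_S(a,b)\,x^{a\cup b\cup S}.
\]
As $J(\emptyset,\emptyset)-1$ is nilpotent, we can define, for $a\neq\emptyset$,
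\begin{equation}\label{eq:stable}
s(a)=\sum_{S\subset I}s_S(a)\,x^{a\cup S}:=J(a,\emptyset)\,J(\emptyset,\emptyset)^{-1/2}.
\end{equation}
Theorem \ref{thm:WFL} is the top coefficient of the identity $J(a,b)=s(a)s(b)$, that is, of
\begin{equation}\label{eq:WFL}
J(a,b)\,J(\emptyset,\emptyset)=J(a,\emptyset)\,J(b,\emptyset).
\end{equation}

Let us compare this with the Lie algebra form of \cite[Conjecture 5.1]{Ar02}, for elements elliptic in the Levi. The endoscopic groups in Arthur's sum are products of two unitary groups, obtained by distributing the elements of $I$ over the two factors. If $a$ and $b$ are nonempty, all his coefficients equal $1$. If $b=\emptyset$, the coefficient is $1/2$ whenever both factors are nontrivial. If moreover $a=\emptyset$, the two factors are unordered. His recursive definition of the stable terms therefore reads
\[
J(\emptyset,\emptyset)=(1+\tfrac12s_+)^2,\qquad J(a,\emptyset)=s(a)(1+\tfrac12s_+),
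\]
where $s_+$ collects the stable terms with $a=\emptyset$ and $S\ne\emptyset$. The solution is \eqref{eq:stable}.

\subsection{A consequence for Chow motives}

\begin{cor}\label{cor:Chow}
Let $B$ be as in Theorem \ref{thm:JR} and put $\epsilon=[\operatorname{Spec}k_0(\sqrt\delta)]-1$. Then $\sum_i\epsilon^i[\Hilb^i(B)]=[\Lag(B)]$ in the Grothendieck ring of rational Chow motives over $k_0$, tensored with $\bA$ over $\ZZ[\LL]$.
\end{cor}
\begin{proof}
Denef and Loeser \cite{DL} attach virtual Chow motives to sets definable over all pseudo-finite fields containing $k_0$. Their map is a ring homomorphism which satisfies relation (3) and extends the usual map on varieties. So it suffices to prove the identity in the ring of Definition \ref{def:K} for this class of fields. Where $\delta$ is not a square, $\epsilon=-1$ and Theorem \ref{thm:JR} applies. Where it is a square, $\epsilon=1$, and each of the two choices of $\sqrt\delta$ identifies $\Lag(B)$ with the set of all ideals of $B\otimes k$.
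\end{proof}

\section{Lattice sums}\label{sec:aux}

For the first proposition, let $W$ be the set of all indices and let $n=\deg P\ge1$. For a rational $\fa\in\cX$, put
\[
Z(\fa;z)=\sum_{\Lambda\supset\fa}z^{\deg\Lambda}=\sum_{\Lambda\in\cX/\Gamma}z^{\deg\Lambda}\sum_{m:\ \pi^m\fa\subset\Lambda}z^{\nu(\pi^m)}.
\]
The condition on $m$ bounds each $m_j$ from below, and is independent of $m_j$ once $m_j$ is large. So $Z(\fa;z)\prod_j(1-z^{f_j})$ is a Laurent polynomial, uniformly for $\fa$ in a bounded family. The elements $1-(-\LL)^{-f}$, for $f\ge1$, are units of $\bA$. We can thus define
\[
F(\fa)=Z(\fa;-\LL^{-1}),\qquad
G(\fa)=\sum_{\xi_0\in\Xi}\ \sum_{\Lambda\in\cY(\xi_0)/\Gamma'}(-\LL)^{-[\fa\Lambda:\Lambda]},
\]
where $[\fa\Lambda:\Lambda]$ is the $k'$-dimension of $\fa\Lambda$ relative to $\Lambda$. For rational $g\in R^\times$, both functions satisfy
\begin{equation}\label{eq:hom}
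F(g\fa)=(-\LL)^{\nu(g)}F(\fa),\qquad G(g\fa)=(-\LL)^{\nu(g)}G(\fa).
\end{equation}

Let $\langle y,\xi\rangle$ be the coefficient of $t^{-1}$ in $\Tr(y\xi)$. This is a perfect pairing between $Y_N=t^{-N}A/A$ and $A^\vee/t^NA^\vee$. Put
\[
\widehat F_N(\xi)=\sum_{y\in Y_N}F(A+yA)\,\ee(-\langle y,\xi\rangle),
\]
and define $\widehat G_N$ in the same way. Finally, let $\gamma$ be the unit $\LL^{\dim\tilde A/A}\prod_j(1-(-\LL)^{-f_j})$.

\begin{prop}\label{prop:fourier}
Let $\xi\in R^\times\cap A^\vee$ be rational, put $Q=P'\xi$, and suppose that $t^{N-1}\in QA$. Then
\[
\widehat F_N(\xi)=\cM(\xi;-1),\qquad \widehat G_N(\xi)=\gamma\,\cN(\xi).
\]
\end{prop}
\begin{proof}
Consider the transform of $Z(A+yA;z)$, coefficient by coefficient. A lattice $\Lambda\supset A$ contributes the sum of $\ee(-\langle y,\xi\rangle)$ over $(\Lambda\cap t^{-N}A)/A$. This vanishes unless $\Lambda\cap t^{-N}A\subset Q^{-1}A$. As $Q^{-1}A\subset t^{1-N}A$, this inclusion forces $\Lambda\subset t^{1-N}A$, and hence $\Lambda\subset Q^{-1}A$. The sum is then $\LL^{\deg\Lambda}$. So the transform is $\cM(\xi;\LL z)$, which gives the first formula.

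Now let $\Lambda\in\cY(\xi_0)$ and $y\in Y_N$. The function $w\mapsto\langle y,\xi_0w\bar w\rangle$ is a Hermitian form on the $k'$-space $\Lambda/t^N\Lambda$. By self-duality, its radical consists of the $w$ with $yw\in\Lambda$, so its rank is $[\Lambda+y\Lambda:\Lambda]$. By Proposition \ref{prop:sums}(c),
\[
(-\LL)^{-[\Lambda+y\Lambda:\Lambda]}=\LL^{-2nN}\sum_{w\in\Lambda/t^N\Lambda}\ee(\langle y,\xi_0w\bar w\rangle).
\]
Give a bounded definable union of cosets of a lattice its usual volume, normalized so that a lattice and its $h_{\xi_0}$-dual have inverse volumes. Summing over $y$, we get
\[
\widehat G_N(\xi)=\LL^{nN}\sum_{\xi_0\in\Xi}\ \sum_{\Lambda\in\cY(\xi_0)/\Gamma'}\vol(\Lambda\cap\Omega),\qquad \Omega=\{w:\xi_0w\bar w\in\xi+t^NA^\vee\}.
\]
We have $\xi+t^NA^\vee\subset\xi(1+tA)$. So only one $\xi_0$ contributes, namely the one whose valuations at the inert indices have the same parities as those of $\xi$. After rescaling $V$ by powers of the uniformizers, we may assume that $\xi/\xi_0\in\tilde A^\times$.

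The group $\Gamma'$ acts on the pairs $(\Lambda,w)$ with $w\in\Lambda\cap\Omega$ and preserves volumes. The pairs with $w\in\Omega^0:=\Omega\cap\tilde A_E^\times$ form a second bounded fundamental domain. For fixed $w$, multiplication by $w^{-1}$ shows that the lattices containing $w$ have class $\cN(\xi_0w\bar w)$. This equals $\cN(\xi)$, because the ideal $QA$ is the same. Hence
\[
\widehat G_N(\xi)=\LL^{nN}\vol(\Omega^0)\,\cN(\xi).
\]
Modulo $t^q$, every fiber of the norm $\tilde A_E^\times\to\tilde A^\times$ has class $\LL^{nq}\prod_j(1-(-\LL)^{-f_j})$. Indeed, Proposition \ref{prop:sums}(b) treats the residue fields, and each further step is an affine space because the trace is surjective. Moreover,
\[
\vol(\tilde A_E)=\LL^{-\nu(\xi_0)-\dim\tilde A^\vee/\tilde A},\qquad \dim\tilde A/\xi_0^{-1}t^NA^\vee=nN-\nu(\xi_0)-\dim A^\vee/\tilde A .
\]
Since $\dim A^\vee/\tilde A^\vee=\dim\tilde A/A$, we find $\LL^{nN}\vol(\Omega^0)=\gamma$.
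\end{proof}

The remaining propositions are used for Theorem \ref{thm:WFL}. The first is a form of Brion's formula \cite{Br} for boxes.

\begin{prop}[Corners]\label{prop:corner}
Let $\phi:\ZZ^W\times\ZZ^W\to\ZZ$ and $c\ge0$. Suppose that $\phi$ vanishes if some coordinate is $<-c$, and is unchanged when a coordinate $\ge c$ is increased. For $W=W'\sqcup W''$ and $p\in\ZZ^W$, let $\phi_{W'}(p)$ be the value of $\phi$ when the $j$-th pair of coordinates is $(p_j,\infty)$ for $j\in W'$ and $(\infty,p_j)$ for $j\in W''$. If all $m_j\ge2c$, then, as rational functions,
\[
\sum_p\phi(p,m-p)\prod_jz_j^{p_j}=\sum_{W'\sqcup W''=W}\ \sum_p\phi_{W'}(p)\prod_{j\in W'}z_j^{p_j}\prod_{j\in W''}z_j^{m_j-p_j}.
\]
\end{prop}
\begin{proof}
The function $\phi$ is an integer combination of indicator functions of upward orthants whose vertices have coordinates in $[-c,c]$. For such an orthant, the claim is a product of identities
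$\sum_{p=\alpha}^{m-\beta}z^p=z^\alpha/(1-z)+z^{m-\beta}/(1-z^{-1})$.
\end{proof}

Let $\Lambda\in\cY_W(\xi)$ with $\xi\in\Xi_W$, and let $\tau$ be a signed subset of $W\cap I$. Put
\[
\Lambda^\tau=(\Lambda\cap V_\tau^\perp)/(\Lambda\cap V_\tau)\in\cY_{W\setminus\underline\tau}(\xi).
\]

\begin{prop}[Parabolic descent]\label{prop:descent}\leavevmode
\begin{itemize}
\item[(a)] If $W=W'\sqcup W''$, every fiber of the map $\Lambda\mapsto(\Lambda\cap R_{W'},\Lambda^\vee\cap R_{W''})$ from $\cX_W$ to $\cX_{W'}\times\cX_{W''}$ has class $\LL^{r(W',W'')}$.
\item[(b)] Let $M\subset V_\tau$ be an $A_E$-stable lattice and let $M'\in\cY_{W\setminus\underline\tau}(\xi)$. The set of $\Lambda\in\cY_W(\xi)$ with $\Lambda\cap V_\tau=M$ and $\Lambda^\tau=M'$ has class $\LL^{r(\underline\tau,W\setminus\underline\tau)+e_\tau}$, where $e_\tau$ depends only on $\tau$.
\end{itemize}
In both cases, bounded families have bounded preimages.
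\end{prop}
\begin{proof}
We use one fact. If $\varphi$ is an injective endomorphism of an $O$-lattice $H$, then $\varphi$ is surjective on $H\otimes K/O$, and its kernel is a $k$-space of dimension $\ord\det\varphi$, killed by $\det\varphi$.

(a) The data determine $\Lambda'=\Lambda\cap R_{W'}$ and the projection $\bar\Lambda$ of $\Lambda$ to $R_{W''}$. The lattices $\Lambda$ are the graphs of the $O[T]$-linear maps $\bar\Lambda\to R_{W'}/\Lambda'$. Apply the fact to the commutator with $T$ on $\operatorname{Hom}_O(\bar\Lambda,\Lambda')$, whose determinant is the resultant up to sign.

(b) Let $\mathbf N$ be the unipotent radical of the stabilizer of $V_\tau$ in the unitary group. Give it the integral structure defined by $\Lambda_1=M\oplus M'\oplus M^*$, where $M^*\subset V_{-\tau}$ is dual to $M$. By the Iwasawa decomposition, the self-dual $O_E$-lattices with the given data are the $g\Lambda_1$ for $g\in\mathbf N(K)/\mathbf N(O)$. Put $X=\sqrt\delta\,T$. Then $g\Lambda_1$ is $A_E$-stable if and only if $g^{-1}Xg-X\in\mathfrak n(O)$.

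The Lie algebra $\mathfrak n$ is a central extension of $\operatorname{Hom}_E(V_{W\setminus\underline\tau},V_\tau)$ by the space $\mathfrak z$ of skew-Hermitian maps $V_{-\tau}\to V_\tau$. On the quotient, the condition defines a $k$-space of dimension $r(\underline\tau,W\setminus\underline\tau)$. Above each point of this space, it defines an affine space of dimension $e_\tau=\ord\det(\operatorname{ad}X|\mathfrak z)$.
\end{proof}

For a lattice $M\subset V_\tau\cong R_{\underline\tau}$, put
\[
\zeta(M)=\prod_{\alpha\in\tau}f_\alpha\cdot\sum_{p:\ \pi^p\in M}\exp\Big(-\sum_{\alpha\in\tau}f_\alpha p_\alpha\lambda_\alpha\Big),
\]
where $f_{\pm i}=f_i$. We sum this as a rational function of the exponentials and expand it at $\lambda=0$. For $\tau'\subset\tau$, let $M/\tau'$ be the projection of $M$ to $V_{\tau\setminus\tau'}$.

\begin{prop}\label{prop:local}
There are $\QQ$-valued functions $\mu$ on the lattices in the spaces $V_\tau$ with the following properties. They are invariant under the uniformizers, they are definable with finitely many values on bounded families, and $\mu=1$ for $\tau=\emptyset$. Moreover, for $\Lambda\in\cY_W(\xi)$ with $\xi\in\Xi_W$ and $S=W\cap I$, the sum on the left below is regular at $\lambda=0$, and
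\[
\sum_{\sigma\text{ full}}\zeta(\Lambda\cap V_\sigma)\Big|_{\lambda=0}=\sum_\tau(-1)^{|S|-|\tau|}\,\mu(\Lambda\cap V_\tau)\,\omega(\Lambda^\tau),
\]
where $\tau$ runs over all signed subsets of $S$.
\end{prop}
\begin{proof}
Define $u(M)$ recursively by
\begin{equation}\label{eq:u}
\zeta(M)=\sum_{\tau'\subset\tau}u(M\cap V_{\tau'})\,C(M/\tau').
\end{equation}
We show by induction on $|\tau|$ that $u(M)\in\QQ[[\lambda]]$. For large $p_\alpha$, the condition $\pi^p\in M$ says that the other coordinates lie in $M\cap V_{\tau\setminus\alpha}$. So $\zeta$ satisfies \eqref{eq:res} as well. In particular, $u(M)$ has at most simple poles along the hyperplanes $\lambda_\alpha=0$.

Take residues along $\lambda_\alpha=0$ in \eqref{eq:u}. By induction, the terms with $\alpha\in\tau'\ne\tau$ give zero. For $\alpha\notin\tau'$ we have $(M/\tau')\cap V_{\tau\setminus(\tau'\cup\alpha)}=(M\cap V_{\tau\setminus\alpha})/\tau'$. So, by \eqref{eq:res} and \eqref{eq:u}, the residues of these terms add up to $\zeta(M\cap V_{\tau\setminus\alpha})$. This is the residue of the left side, so $u(M)$ has no pole.

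Let $\mu(M)$ be the constant term of $u(M)$. Replacing $M$ by $\pi^pM$ multiplies $\zeta$ and $C$, and hence $u$, by $\exp(-\sum f_\alpha p_\alpha\lambda_\alpha)$. So $\mu$ is invariant. Definability is clear from the construction. Finally, sum \eqref{eq:u} for $M=\Lambda\cap V_\sigma$ over all full $\sigma$, and use that $(\Lambda\cap V_\sigma)/\tau=\Lambda^\tau\cap V_{\sigma\setminus\tau}$ for $\tau\subset\sigma$.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:JR}]
We use induction on $n=\deg P$, for all $k_0$ and $\cS$ at once. If $n=0$, both sides are $1$. Let $n\geq1$. By Proposition \ref{prop:eval}, applied to a one-point set, we may assume that $\cS$ is complete. If $t^q\in(P,Q)$, then changing the lower coefficients of $P$ by multiples of $t^{q+1}$ does not change $B$. So we may assume that $P$ is separable.

Put $D=G-\gamma F$. By Proposition \ref{prop:fourier} and Section \ref{sec:JR}, it suffices to show that $D(A+yA)=0$ for all $y$. Write $D(u,v)=D(uA+vA)$ and $D(y)=D(1,y)$. We prove each assertion below for rational arguments over every complete class obtained by adding parameters. By Proposition \ref{prop:eval}, it then holds in families.

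\bigskip
\textbf{Step 1.} Behavior at infinity.
\bigskip

Let $e_j$ be the idempotent of $R_j$, and write $y=y_j+y'$ with $y_j=e_jy$. Suppose that $y_j$ is so large that its inverse in $R_j$ lies in $\fc$. Then $e_j\in yA$. With $g=y_j+(1-e_j)$ we get
\[
A+yA=(1-e_j)A+yA=g\big((1-e_j)A+(e_j+y')A\big).
\]
By \eqref{eq:hom}, the function $D$ therefore has the following property.

\smallskip
$(*)_j$ \emph{If $y_j$ is large enough, uniformly in $y'$, then its value at $y$ is $(-\LL)^{\nu_j(y_j)}$ times a function of $y'$.}
\smallskip

This property is preserved by translations and linear combinations.

\bigskip
\textbf{Step 2.} One has $D(y+t^{-1})=D(y)$.
\bigskip

Put $D_1(y)=D(y+t^{-1})-D(y)$. For each $j$, choose a rational $c_j\in R_j$, and let $\Delta_j$ be the operator sending $\Phi$ to $\Phi(\cdot+c_j)-\Phi$. Put $D_2=(\prod_j\Delta_j)D_1$. By $(*)_j$, we have $D_2(y)=0$ as soon as some $y_j$ is large. So $D_2$ is supported on some $Y_{N_0}$, which we take to contain $t^{-1}$ and the $c_j$.

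We compute the Fourier transform of $D_2$ at a point of $A^\vee/t^{N_0}A^\vee$. After adding this point to the parameters, lift it to a rational $\xi\in R^\times\cap A^\vee$. We may sum over $Y_N$ for any $N\ge N_0$, and we choose $N$ as in Proposition \ref{prop:fourier}. The transform is
\[
\gamma\,\big(\cN(\xi)-\cM(\xi;-1)\big)\,\big(\ee(\langle t^{-1},\xi\rangle)-1\big)\prod_j\big(\ee(\langle c_j,\xi\rangle)-1\big).
\]
Represent $P'\xi$ by a polynomial $Q_1$ of degree less than $n$. By Euler's formula, $\Tr\xi$ is the coefficient of $T^{n-1}$ in $Q_1$. If it is not a unit, then $\langle t^{-1},\xi\rangle=0$. If it is a unit, then $Q_1$ is a unit times a monic polynomial of degree $n-1$, and the induction hypothesis for the ideal $(Q_1,P)$ gives $\cN(\xi)=\cM(\xi;-1)$. So the transform vanishes at every point. By Proposition \ref{prop:eval} and Fourier inversion, $D_2=0$ for all choices of the $c_j$.

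Now remove the operators $\Delta_j$ one at a time. Suppose that $\Phi$ satisfies $(*)_j$ and that $\Delta_j\Phi=0$ for all $c_j$. Then $\Phi$ is independent of $y_j$. But for large $y_j$, dividing $y_j$ by $\pi_j$ multiplies $\Phi$ by $(-\LL)^{-f_j}$. As $1-(-\LL)^{-f_j}$ is a unit, $\Phi=0$. We conclude that $D_1=0$.

\bigskip
\textbf{Step 3.} Conclusion.
\bigskip

By Step 2 and \eqref{eq:hom}, we have $D(u,v+t^{-1}u)=D(u,v)$ whenever $u$ is invertible. So, for invertible $y$,
\[
D(1,y)=D(1,y+t^{-1})=D(-ty,y+t^{-1})=D(-ty,t^{-1})=(-\LL)^{-n}D(1,t^2y).
\]
In the second equality the lattice is unchanged. Taking $y=1$ gives $(1-(-\LL)^{-n})D(A)=0$, so $D(A)=0$. For any invertible $y$, iterate until $t^{2q}y\in A$. This gives $D(y)=0$. Since every class modulo $A$ has an invertible representative, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:WFL}]
We prove \eqref{eq:WFL}. For now $a$ and $b$ may be empty. Put $c=a\cup b$, and $W=c\cup S$ with $S\subset I$. Call a function of $m\in\ZZ^W$ a \emph{quasi-polynomial} if, when all $m_j$ are large, it equals
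\[
\sum_{b'\subset c}(-1)^{\sum_{j\in b'}m_j}\,\varphi_{b'}(m)
\]
for some polynomials $\varphi_{b'}$ over $\cK$. These polynomials are unique, since $\cK$ is a $\QQ$-algebra. Call $2^{|c|}(-1)^{d_b}\varphi_b(0)$ the \emph{$b$-term} of the function. Step 1 shows that $\cN_W(\pi^m)$ is a quasi-polynomial. Let $N_S(a,b)$ be its $b$-term, and put
\[
N(a,b)=\sum_{S\subset I}N_S(a,b)\,x^{c\cup S}\in\cH.
\]

\bigskip
\textbf{Step 1.} The linear side.
\bigskip

Writing each lattice as $\pi^{-p}\Lambda$, with $\Lambda$ in the fundamental domain, gives
\[
\cM_W(\pi^m;z)=\sum_{\Lambda\in\cX_W/\Gamma}z^{\deg\Lambda}\sum_{p:\ \pi^p\in\Lambda,\ \pi^{m-p}\in\Lambda^\vee}z^{\nu(\pi^p)}.
\]
Proposition \ref{prop:corner} applies to the inner sum, uniformly in $\Lambda$. The corner $(W',W'')$ involves only $\Lambda'=\Lambda\cap R_{W'}$ and $\Lambda''=\Lambda^\vee\cap R_{W''}$. Since $A_W\cap R_{W'}=P_{W''}A_{W'}$, we have
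\[
\deg\Lambda=r(W',W'')+\deg\Lambda'+d_{W''}-\deg\Lambda''.
\]
Put $Z_W(z)=Z(A_W;z)$, with $Z_\emptyset=1$. For large $m$, Proposition \ref{prop:descent}(a) now gives
\begin{equation}\label{eq:linear}
\cM_W(\pi^m;z)=\sum_{W'\sqcup W''=W}(\LL z)^{r(W',W'')}\,z^{d_{W''}+\nu_{W''}(\pi^m)}\,Z_{W'}(z)\,Z_{W''}(z^{-1}).
\end{equation}

Substitute $z=-\exp(\eta)$ and expand in $\cK((\eta))$. Each coefficient on the right of \eqref{eq:linear} is a quasi-polynomial, and its $b$-term comes from the summands with $W''\cap c=b$. The left side has no pole at $\eta=0$, and by \eqref{eq:JR} its value there is $\cN_W(\pi^m)$.

Let $\cH_z$ be defined like $\cH$, but over $\cK((\eta))$ and with $\LL z$ in place of $-\LL$. In $\cH_z$, put
\begin{align*}
\mathcal A(a)&=2^{|a|}\sum_{S\subset I}Z_{a\cup S}(z)\,x^{a\cup S},\\
\mathcal B(b)&=2^{|b|}(-1)^{d_b}\sum_{S\subset I}z^{d_{b\cup S}}Z_{b\cup S}(z^{-1})\,x^{b\cup S}.
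\end{align*}
Taking $b$-terms in \eqref{eq:linear} shows that $\mathcal A(a)\mathcal B(b)$ has no pole at $\eta=0$, and that its value there is $N(a,b)$. As $\cH_z$ is commutative, it follows that
\begin{equation}\label{eq:N}
N(a,b)\,N(\emptyset,\emptyset)=N(a,\emptyset)\,N(\emptyset,b).
\end{equation}

\bigskip
\textbf{Step 2.} The unitary side.
\bigskip

Write $\pi^m=\xi w\bar w$ with $\xi\in\Xi_W$, where $w_j=\pi_j^{\lfloor m_j/2\rfloor}$ for $j\in c$ and $w_i=(1,\pi_i^{m_i})$ for $i\in S$. Then $\cN_W(\pi^m)$ is the class of the lattices in $\cY_W(\xi)$ that contain $w$. For large $m$, the inert part of $w$ lies in every lattice of a fixed bounded fundamental domain. Hence
\[
\cN_W(\pi^m)=\sum_{\Lambda\in\cY_W(\xi)/\Gamma'}\#\Big\{p\in\ZZ^S:\sum_{i\in S}(\pi_i^{p_i},\pi_i^{m_i-p_i})\in\Lambda\Big\}.
\]
Apply Proposition \ref{prop:corner} with $z_i=\exp(-f_i\lambda_i)$. The cardinality on the right, multiplied by $\prod_{i\in S}f_i$, is the value at $\lambda=0$ of
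\[
\sum_{\sigma\text{ full}}\zeta(\Lambda\cap V_\sigma)\prod_{i:\ -i\in\sigma}\exp(-f_im_i\lambda_i).
\]
Restrict $\lambda$ to a general line and take the constant term of each summand. This shows that the value is a polynomial in $m$, and Proposition \ref{prop:local} computes this polynomial at $m=0$. The element $\xi$ records the parities of the $m_j$ for $j\in c$. Therefore
\[
N_S(a,b)\prod_{i\in S}(-f_i)=\sum_{\xi\in\Xi_W}\kappa_b(\xi)\sum_{\Lambda\in\cY_W(\xi)/\Gamma'}\ \sum_\tau(-1)^{|\tau|}\mu(\Lambda\cap V_\tau)\,\omega(\Lambda^\tau).
\]

Let $\iota$ be the automorphism of $\cH$ which multiplies $x^W$ by $\prod_{i\in W\cap I}(-f_i)$. Apply Proposition \ref{prop:descent}(b) for each $\tau$, and recall that $r(\underline\tau,W\setminus\underline\tau)$ is even. We obtain
\[
\iota N(a,b)=J(a,b)\,U,\qquad U=\sum_\tau(-1)^{|\tau|}\,\LL^{e_\tau}\Big(\sum_M\mu(M)\Big)x^{\underline\tau}.
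\]
Here $\tau$ runs over the signed subsets of $I$, and $M$ runs over the $O_E[T]$-stable lattices in $V_\tau$ modulo the uniformizers. The element $U$ does not depend on $a$ and $b$. It is a unit because $U-1$ is nilpotent.

\bigskip
\textbf{Step 3.} Conclusion.
\bigskip

Apply $\iota$ to \eqref{eq:N} and cancel $U^2$. This gives
\[
J(a,b)J(\emptyset,\emptyset)=J(a,\emptyset)J(\emptyset,b).
\]
If $\Lambda\in\cY_{b\cup S}(\xi)$ and $\sigma$ is full, then $\Lambda^\sigma$ is self-dual in $V_b$, so $\kappa_b(\xi)=1$. Hence $J(\emptyset,b)=J(b,\emptyset)$, and \eqref{eq:WFL} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fail}]
We use a variant of Ekedahl's invariants \cite{Ek}. Let $\mathcal R$ be the Grothendieck ring, with respect to direct sums and tensored with $\QQ$, of finite continuous $\FF_2$-representations of the absolute Galois group of $k_0$. By the Krull--Schmidt theorem, the indecomposable representations form a basis of $\mathcal R$.

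By Bittner \cite{Bi}, $K_0(\mathrm{Var}_{k_0})$ is presented by the smooth projective varieties and the blow-up relations. The blow-up and K\"unneth formulas then show that
\[
X\mapsto\sum_i[H^i(X_{\bar k_0},\FF_2)]\,u^i
\]
defines a ring homomorphism sending $\LL$ to $u^2$. It extends to a homomorphism $H:K_0(\mathrm{Var}_{k_0})\otimes\bA\to\mathcal R((u))$.

Suppose that the $\epsilon_i$ exist. For $e\in k_0^\times$, take $P=T^2-e$ and $Q=t$, and let $\{e\}$ be the class of $\operatorname{Spec}B$. The varieties $\Hilb^i(B)$ have classes $1$, $\{e\}$, $1$. The geometric points of $\Lag(B)$ are the subsets of the two roots of $P$, with the Galois action twisted by complementation through $k_0(\sqrt\delta)$. So $[\Lag(B)]=\{\delta\}+\{\delta e\}$. Subtracting the identity for $e=1$ gives
\begin{equation}\label{eq:false}
\{\delta e\}-\{\delta\}=\epsilon_1(\{e\}-2).
\end{equation}

There is a finite Galois extension $k_1\ni\sqrt\delta$ of $k_0$, with group $G_1$, such that all coefficients of $H(\epsilon_1)$ come from representations of $G_1$. Choose $e$ with $\sqrt e\notin k_1$, so that $k_1(\sqrt e)$ has group $G_1\times C_2$. Apply $H$ to \eqref{eq:false} and take the coefficient of $u^0$.

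The representation $H(\{\delta e\})$ is indecomposable of dimension $2$, and both $G_1$ and $C_2$ act nontrivially on it. All other terms are of the form $M$ or $M\boxtimes\FF_2[C_2]$, with $M$ an indecomposable representation of $G_1$. On $M$ the group $C_2$ acts trivially. The representation $M\boxtimes\FF_2[C_2]$ is indecomposable, as its endomorphism ring $\operatorname{End}(M)\otimes\FF_2[C_2]$ is local, and it has dimension $2$ only if $M$ is trivial. So nothing cancels $H(\{\delta e\})$, a contradiction.
\end{proof}

\end{document}
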